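\documentclass[a4paper,twoside,11pt,reqno]{amsart}

\usepackage[headings]{fullpage}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Qlbar}{\overline{\Q}_\ell}
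\newcommand{\iso}{\simeq}
\newcommand{\lisim}{\overset{\sim}{\longrightarrow}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{A Galois characterization of totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an arbitrary field has the same absolute Galois group as $\Q$ if and only if it carries a henselian valuation with divisible value group and residue field $\Q$. The same holds with $\Q$ replaced by any totally real number field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a field with separable closure $\bar F$ and absolute Galois group $\Gal_F$. Suppose that $F$ carries a henselian valuation whose value group is divisible and whose residue field $K$ has characteristic zero. Then the action on the residue field defines an isomorphism
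\[\Gal_F\lisim \Gal_K.\]
Examples are $K$ itself, with the trivial valuation, and the field of Puiseux series over $K$. Among all fields, $K$ can therefore be determined by $\Gal_K$ at best up to this construction.

For local fields of characteristic zero the situation is understood. By Artin and Schreier, a field with the absolute Galois group of $\R$ is real closed. By Koenigsmann \cite{Koe95} and Efrat \cite{Efr95}, following Pop \cite{Pop88}, a field with the absolute Galois group of a finite extension of $\Q_p$ is $p$-adically closed. For number fields, the theorem of Neukirch and Uchida recovers $K$ from $\Gal_K$, but only among number fields. Koenigsmann has conjectured, in the case $K=\Q$, that no assumption on the second field is needed.

\begin{conj}
Let $K$ be a number field and $F$ an arbitrary field. Then $\Gal_F\iso \Gal_K$ if and only if $F$ carries a henselian valuation with divisible value group and residue field isomorphic to $K$.
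\end{conj}

The closest earlier work concerns the \textit{birational section conjecture}. If $V/K$ is a curve, then the fixed field of a section of $\Gal_{K(V)}\to\Gal_K$ has absolute Galois group $\Gal_K$, and the conjecture above predicts that the section lies over a rational point of the completion of $V$. This is how Koenigsmann \cite{Koe05} derived the birational section conjecture over $p$-adic fields from their Galois characterization. Over number fields, Hoshi \cite{Hos14} and Stix \cite{Sti15} obtained results under additional hypotheses on the section. Most recently, Steklov \cite{Ste26} reduced the case $K=\Q$ to the finite ramification of a certain $\ell$-adic representation. These results do not establish the conjecture above for any number field. We prove it for $\Q$ and, more generally, for all totally real fields.

\begin{theoremA}[see Theorem \ref{thm:main}]
Let $K$ be a totally real number field, $F$ an arbitrary field and $\sigma\colon\Gal_K\to\Gal_F$ an isomorphism of profinite groups. Then $F$ carries a unique henselian valuation with residue field isomorphic to $K$. Its value group is divisible, and $\sigma^{-1}$ is given by the action of $\Gal_F$ on the residue field of $\bar F$, for a suitable identification of this residue field with $\bar K$.
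\end{theoremA}

For instance, $\Q$ is the only Hilbertian field, and the only subfield of $\R$, whose absolute Galois group is isomorphic to $\Gal_\Q$, see Corollary \ref{cor:hilbertian}. By the observation recalled above, Theorem A also implies the birational section conjecture over $K$.

The proof depends on the potential modularity of two-dimensional Galois representations and on the construction of abelian varieties from Hilbert modular forms. For this reason we do not prove the conjecture for number fields with a complex place.

\subsection{Method of proof}
The first step is to find $K$ inside $F$. It combines the local characterizations with a splitting argument of the kind used by Uchida \cite{Uch81}, and it works for all number fields.

\begin{theoremB}[see Theorem \ref{thm:constants} and Proposition \ref{prop:places}]
Let $K$ be a number field and $\sigma\colon\Gal_K\to\Gal_F$ an isomorphism. Then there is a $\sigma$-equivariant embedding $\bar K\subset \bar F$. For every finite place $v$ of $K$, the inclusion $\bar K\subset\bar K_v$ extends to a $\Gal_{K_v}$-equivariant place $\pi_v\colon \bar F\to\bar K_v\cup\{\infty\}$.
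\end{theoremB}

It then suffices to show that $\pi_v(F)\subset K\cup\{\infty\}$ for a single place $v$. So let $t\in F$. We have to prove that the $p$-adic number $\pi_v(t)$ lies in $K$. We regard $t$ as the modulus of an abelian variety. Since $\Gal_K$ acts on $\bar F$, its Tate module provides two-dimensional representations
\[\rho_{t,\lambda}\colon\Gal_K\longrightarrow\GL_2(E_\lambda).\]
At $v$, they come from an abelian variety $\cA_v/K_v$ with modulus $\pi_v(t)$. By potential modularity, they also come from an abelian variety $C/K$. We show that $\cA_v$ and $C$ are isogenous over $K_v$, and conclude from this that $\pi_v(t)\in K$.

The use of modularity to pass from local points to a global abelian variety is due to Helm and Voloch \cite{HV11}. Galois representations obtained from a family by means of a section appear in \cite{Hos14,Sti15,Ste26}, where the family is the Legendre family of elliptic curves.

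\subsection{The use of a Shimura curve}
Elliptic curves present two difficulties. The first is that $t$ could be $v$-adically close to a cusp for infinitely many $v$, in which case the representations are infinitely ramified. This is the case left open in \cite{Ste26}. We use abelian surfaces with quaternionic multiplication instead. They have potentially good reduction everywhere, so that ramification is detected on the $5$-torsion. Families without degenerate fibers were combined with modularity by Alp\"oge \cite{Alp21} in his work on the effective Mordell conjecture. Zhou \cite{Zho26} removes the cusps of the Fermat curve in a related way, modulo $\ell$. As the Shimura curve has no real points, we work on its Atkin--Lehner quotient, which is a projective line, and linearize the Galois action by Ribet's method \cite{Rib04}.

The second difficulty is that abelian varieties over a $p$-adic field with isomorphic Tate modules need not be isogenous. It disappears when the local representation is irreducible, as the following consequence of the theorems of Tate and of Serre and Tate shows.

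\begin{theoremC}[see Theorem \ref{thm:isogeny}]
Let $k/\Q_p$ be finite and let $A_1,A_2$ be abelian varieties of $\GL_2(E)$-type over $k$ with potentially good reduction. Assume that $V_\lambda A_1\iso V_\lambda A_2$ for all primes $\lambda$ of $E$, and that this representation is absolutely irreducible for one $\lambda\nmid p$. Then $A_1$ and $A_2$ are isogenous.
\end{theoremC}

We obtain irreducibility by translating $t$ so that $\pi_v(t)$ is close to an elliptic point of order $6$. The same condition supplies the supercuspidal place that is needed to construct $C$ when the degree of the totally real field is even.

\subsection{Outline of the paper}
Section \ref{sec:local} contains the valuation theory and the proof of Theorem B. In Section \ref{sec:gl2} we prove Theorem C and put potential modularity into the form that we need. The representations $\rho_{t,\lambda}$ are constructed and studied in Section \ref{sec:qm}. Theorem A is proved in Section \ref{sec:proof}.

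\subsection*{Notation}
Valuations are Krull valuations and may be trivial. For each place $v$ of a number field $K$ we fix an embedding $\bar K\subset\bar K_v$, and with it $\Gal_{K_v}\subset\Gal_K$. Finite places are normalized by $v(K_v^\times)=\Z$. For an abelian variety $A$ in characteristic zero we put $TA=\prod_\ell T_\ell A$, $VA=TA\otimes\Q$ and $V_\ell A=T_\ell A\otimes\Q$. We write $\Hom^0=\Hom\otimes\Q$, and ${}^gA$ for the conjugate of $A$ by a field automorphism $g$. The cyclotomic character has Hodge--Tate weight $1$.

\section{Fields with the Galois group of a number field}\label{sec:local}
\subsection{Galois-trivial extensions}
\begin{defi}
An extension $F/K$ of fields of characteristic zero is \textbf{Galois-trivial} if the restriction $\Gal_F\to\Gal_K$ is bijective.
\end{defi}
In this case $K$ is algebraically closed in $F$. We identify the two groups, so that $\Gal_K$ acts on $\bar F$.

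\begin{lem}\label{lem:henselian}
Let $w$ be a valuation of a field $F$ with value group $\Gamma$ and residue field $K$ of characteristic zero.
\begin{enumerate}
\item If $w$ is henselian and $\Gamma$ is divisible, then the action on the residue field of $\bar F$ is an isomorphism $\Gal_F\to\Gal_K$.
\item Assume that $F/K$ is a Galois-trivial extension and that the place of $w$ is the identity on $K$. Then $w$ is henselian and $\Gamma$ is divisible. There is no other henselian valuation of $F$ whose residue field is isomorphic to $K$, provided that $K$ is a number field.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\bar w$ be an extension of $w$ to $\bar F$, with stabilizer $D\subset\Gal_F$. Then $w$ is henselian if and only if $D=\Gal_F$. As the residue characteristic is zero, ramification theory \cite[\S\S 5.2--5.3]{EP05} gives an exact sequence
\[1\to\Hom\bigl((\Gamma\otimes\Q)/\Gamma,\bar K^\times\bigr)\to D\to\Gal_K\to1.\]
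The first term vanishes if and only if $\Gamma$ is divisible. This proves (1).

In (2), the subfield $\bar K\subset\bar F$ maps isomorphically onto the residue field of $\bar w$. Hence $D\to\Gal_K$ is the restriction map. It is surjective on $D$ and injective on $\Gal_F$, so $D=\Gal_F$ and $\Gamma$ is divisible. Finally, two henselian valuations whose residue fields are not separably closed are comparable \cite[Theorem 4.4.2]{EP05}. If both residue fields are number fields, the finer valuation induces a valuation of residue characteristic zero on the residue field of the coarser one. Such a valuation of a number field is trivial.
\end{proof}

\subsection{Local theory}
A field of characteristic zero is \textbf{$p$-adically closed} if it has a henselian valuation with the following properties: the residue field is finite of characteristic $p$, the value group $\Gamma$ has a convex subgroup $\Z$ containing the value of $p$, and $\Gamma/\Z$ is divisible.

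\begin{thm}[Koenigsmann, Efrat, Pop]\label{thm:KEP}
A field whose absolute Galois group is isomorphic to that of a finite extension of $\Q_p$ is $p$-adically closed.
\end{thm}
\begin{proof}
This is \cite[Theorem 4.1]{Koe95}. See also \cite{Efr95} for $p\neq2$.
\end{proof}

\begin{lem}\label{lem:localplace}
Let $M$ be $p$-adically closed (resp.\ real closed). Then there are a finite extension $k/\Q_p$ (resp.\ $k=\R$), an isomorphism $\Gal_M\iso\Gal_k$ and an equivariant place $\bar M\to\bar k\cup\{\infty\}$.
\end{lem}
\begin{proof}
In the first case consider the coarsening with value group $\Gamma/\Z$. It is henselian, and its residue field $M_0$ is a henselian discretely valued field of characteristic zero with finite residue field. The completion $k$ of $M_0$ is finite over $\Q_p$, and $\Gal_k\iso\Gal_{M_0}$ by Krasner's lemma. In the second case the convex hull of $\Z$ is a henselian valuation ring with divisible value group, whose residue field $M_0$ is a real closed subfield of $k=\R$. In both cases we apply Lemma \ref{lem:henselian} (1) and compose the place of $\bar M$ with $\bar M_0\subset\bar k$.
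\end{proof}

\subsection{The field of constants}
\begin{thm}\label{thm:constants}
Let $K$ be a number field, $F$ a field and $\sigma\colon\Gal_K\to\Gal_F$ an isomorphism. Then there is an embedding $\iota\colon\bar K\to\bar F$ with $\sigma(g)\circ\iota=\iota\circ g$ for all $g\in\Gal_K$. In particular, $\iota$ makes $F$ a Galois-trivial extension of $K$.
\end{thm}
\begin{proof}
For a finite place $v$ of $K$, let $M_v\subset\bar F$ be the fixed field of $\sigma(\Gal_{K_v})$. It is $p$-adically closed by Theorem \ref{thm:KEP}, so $F$ has characteristic zero. Choose any embedding $\iota_0\colon\bar K\to\bar F$ and define
\[\alpha\colon\Gal_K\longrightarrow\Gal_\Q=\Gal(\bar K/\Q),\qquad\alpha(g)=\iota_0^{-1}\sigma(g)\iota_0.\]

Suppose that $K_v=\Q_p$, and apply Lemma \ref{lem:localplace} to $M_v$. By local class field theory, the maximal abelian pro-$p$ quotient of $\Gal_k$ has rank $[k:\Q_p]+1$. Since $\Gal_k\iso\Gal_{\Q_p}$, we have $k=\Q_p$. The place of Lemma \ref{lem:localplace} restricts along $\iota_0$ to an embedding $\bar K\to\overline{\Q}_p$. By equivariance, $\alpha(\Gal_{K_v})$ is the full decomposition group of this embedding in $\Gal_\Q$.

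Let $N/\Q$ be a finite Galois extension containing $K$, and let $N'/K$ be the Galois extension with $\Gal_{N'}=\alpha^{-1}(\Gal_N)$. By the previous paragraph, a place $v$ with $K_v=\Q_p$ splits completely in $N'$ if and only if $p$ splits completely in $N$, that is, if and only if $v$ splits completely in $N$. These places have density one, so $N'=N$ by Chebotarev's theorem. Thus $\alpha$ induces injections
\[\Gal(N/K)\hookrightarrow\Gal(N/\Q)\]
for all such $N$. It follows that $\alpha$ is injective and that its image has index $[K:\Q]$. By the theorem of Neukirch and Uchida \cite[Theorem 12.2.1]{NSW08}, an isomorphism between open subgroups of $\Gal_\Q$ is conjugation by an element $\gamma\in\Gal_\Q$. Hence $\alpha(g)=\gamma g\gamma^{-1}$, and $\iota=\iota_0\circ\gamma$ has the required property.
\end{proof}

\begin{prop}\label{prop:places}
Let $F$ be a Galois-trivial extension of a number field $K$, and let $v$ be a finite or real place of $K$. There is a $\Gal_{K_v}$-equivariant place
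\[\pi_v\colon\bar F\longrightarrow\bar K_v\cup\{\infty\}.\]
If $v$ is finite, it can be chosen to be the identity on $\bar K$.
\end{prop}
\begin{proof}
The fixed field of $\Gal_{K_v}$ in $\bar F$ is $p$-adically closed or real closed. For real $v$ the assertion is Lemma \ref{lem:localplace}. For finite $v$, the lemma gives a place $\pi\colon\bar F\to\bar k\cup\{\infty\}$ which is equivariant for an isomorphism $\Gal_{K_v}\to\Gal_k$. The embedding $\pi|_{\bar K}$ defines a $p$-adic place of $\bar K$ fixed by $\Gal_{K_v}$. Distinct decomposition groups have trivial intersection \cite[Corollary 12.1.3]{NSW08}, so this is the place given by $\bar K\subset\bar K_v$. We may therefore identify $\bar k$ with $\bar K_v$ over $\Q_p$ in such a way that $\pi$ is the identity on $\bar K$. An element of $\Gal(\bar K_v/\Q_p)$ is determined by its restriction to $\bar K$. Hence the isomorphism $\Gal_{K_v}\to\Gal_k$ is the identity.
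\end{proof}

We fix such places $\pi_v$. By equivariance, $\pi_v(F)\subset K_v\cup\{\infty\}$.

\section{Abelian varieties of \texorpdfstring{$\GL_2$}{GL2}-type}\label{sec:gl2}
Abelian varieties up to isogeny over a field form a semisimple $\Q$-linear abelian category. In particular, we can form images of idempotents and tensor products with finite-dimensional vector spaces.

\begin{defi}
Let $E$ be a number field and $k$ a field of characteristic zero. An \textbf{abelian variety of $\GL_2(E)$-type} over $k$ is an abelian variety $A/k$ of dimension $[E:\Q]$, taken up to isogeny, together with a ring homomorphism $E\to\End^0_k(A)$.
\end{defi}
Then $V_\ell A$ is free of rank two over $E_\ell=E\otimes\Q_\ell$, and we write $V_\ell A=\prod_{\lambda\mid\ell}V_\lambda A$.

\subsection{Local properties}
The following facts are well known.
\begin{lem}\label{lem:compatible}
Let $A/k$ be of $\GL_2(E)$-type.
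\begin{enumerate}
\item If $k=\R$, then complex conjugation has determinant $-1$ on every $V_\lambda A$.
\item Let $k/\Q_p$ be finite and assume that $A$ has potentially good reduction. For $\lambda\nmid p$, inertia acts on $V_\lambda A$ through a finite quotient. The trace of an element of the Weil group lies in $E$ and is independent of $\lambda\nmid p$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Complex conjugation is an $E$-linear involution of the two-dimensional $E$-vector space $\mathrm H_1(A(\CC),\Q)$. It interchanges the two parts of the Hodge decomposition, so it is not $\pm1$.

(2) By \cite[\S2]{ST68}, inertia acts through a finite quotient, and an element of the Weil group acts on all $V_\ell A$, $\ell\neq p$, through one quasi-endomorphism $\varphi$ of the geometric special fiber. It commutes with $E$. For each $a\in E$, the $\Q_\ell$-trace of $a\varphi$ is a rational number independent of $\ell$. Since the trace form of $E$ is nondegenerate, the $E_\ell$-trace of $\varphi$ lies in $E$ and is independent of $\ell$.
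\end{proof}

\begin{thm}\label{thm:isogeny}
Let $k/\Q_p$ be finite and let $A_1,A_2$ be of $\GL_2(E)$-type over $k$ with potentially good reduction. Assume that $V_\lambda A_1\iso V_\lambda A_2$ as $E_\lambda[\Gal_k]$-modules for all $\lambda$, and that this module is absolutely irreducible for one $\lambda\nmid p$. Then there is an $E$-linear quasi-isogeny $h\colon A_1\to A_2$ over $k$. For every prime $\ell$, including $\ell=p$, we have
\[\Hom_{E_\ell[\Gal_k]}(V_\ell A_1,V_\ell A_2)=E_\ell\cdot V_\ell h.\]
\end{thm}
\begin{proof}
Choose a finite Galois extension $k'/k$, with group $\Delta$, over which $A_1$ and $A_2$ have good reduction. Let $\widetilde A_i$ be the abelian scheme over the ring of integers of $k'$ and let $\bar A_i$ be its special fiber over the finite residue field. The group $\Delta$ acts semilinearly on $\widetilde A_i$ and $\bar A_i$, and hence by conjugation on homomorphisms. Consider the $E$-vector space
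\[H:=\Hom^0_E(\bar A_1,\bar A_2)^\Delta.\]

Step 1: We claim that $\dim_EH=1$.

For $\ell\neq p$, Tate's theorem over finite fields \cite{Tat66} gives a $\Delta$-equivariant isomorphism
\[\Hom^0(\bar A_1,\bar A_2)\otimes\Q_\ell\lisim\Hom_{\Gal_{k'}}(V_\ell A_1,V_\ell A_2).\]
Passing to $E$-linear $\Delta$-invariant elements, we obtain
\begin{equation}\label{eq:ladic}
H\otimes\Q_\ell\lisim\Hom_{E_\ell[\Gal_k]}(V_\ell A_1,V_\ell A_2).
\end{equation}
The claim follows by applying Schur's lemma to the absolutely irreducible component.

Step 2: We claim that every element of $H$ lifts to the $p$-divisible groups, up to an integer multiple.

There are $\Delta$-equivariant maps
\begin{align*}
\Hom_{\Gal_{k'}}(T_pA_1,T_pA_2)&\iso\Hom(\widetilde A_1[p^\infty],\widetilde A_2[p^\infty])\\
&\hookrightarrow\Hom(\bar A_1[p^\infty],\bar A_2[p^\infty])\iso\Hom(\bar A_1,\bar A_2)\otimes\Z_p.
\end{align*}
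The first is \cite[Theorem 4]{Tat67}. The second is reduction, which is injective by \cite[Lemma 1.1.3]{Kat81}. The third is the $p$-adic case of Tate's theorem over finite fields \cite{WM71}. They induce an $E_p$-linear injection
\begin{equation}\label{eq:padic}
\Hom_{E_p[\Gal_k]}(V_pA_1,V_pA_2)\hookrightarrow H\otimes\Q_p.
\end{equation}
The source contains an isomorphism, so its $\Q_p$-dimension is at least $[E:\Q]$. By Step 1 this is the dimension of the target. Thus \eqref{eq:padic} is bijective, which proves the claim.

Step 3: We construct $h$.

By Step 2, there is a homomorphism $0\neq\bar h\in H$ such that $\bar h[p^\infty]$ lifts. By the theorem of Serre and Tate \cite[Theorem 1.2.1]{Kat81}, $\bar h$ lifts compatibly modulo all powers of the maximal ideal. By Grothendieck's existence theorem, it lifts to a homomorphism $h\colon\widetilde A_1\to\widetilde A_2$. Reduction is injective on homomorphisms, so $h$ is $E$-linear and $\Delta$-invariant, and its generic fiber descends to $k$. The displayed equality follows from \eqref{eq:ladic} and \eqref{eq:padic}. Its left side contains an isomorphism, so $V_\ell h$ is bijective and $h$ is an isogeny.
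\end{proof}

\subsection{Potential modularity}
The next statement is a standard consequence of Taylor's method \cite{Tay02}, compare \cite{Die04,Sno09}. We include its derivation.

\begin{prop}\label{prop:modularity}
Let $K$ be totally real, $\ell\geq7$ a prime unramified in $K$, and $\rho\colon\Gal_K\to\GL_2(\Qlbar)$ a continuous representation. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item $\rho$ is unramified almost everywhere, and $\det\rho(c)=-1$ for all complex conjugations $c$.
\item At each $u\mid\ell$, $\rho$ is crystalline with Hodge--Tate weights $\{0,1\}$ for every embedding $K_u\to\Qlbar$.
\item The reduction of $\rho$ is irreducible on $\Gal_{K(\zeta_\ell)}$.
\item There is a finite place $v\nmid\ell$ such that $\rho$ is irreducible on $\Gal_{K_v}$.
\end{enumerate}
Then there are a number field $E\subset\Qlbar$ and an abelian variety $C/K$ of $\GL_2(E)$-type with $V_\ell C\otimes_{E_\ell}\Qlbar\iso\rho$.
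\end{prop}
\begin{proof}
By (b) and \cite[Lemma 1.4.3]{BLGGT14}, $\rho$ is potentially diagonalizable with distinct Hodge--Tate weights at the places above $\ell$. Together with (a), (c) and $\ell\geq6$, these are the hypotheses of \cite[Theorem C]{BLGGT14} in dimension two. That theorem provides a finite, totally real Galois extension $K'/K$ such that $\rho|_{\Gal_{K'}}$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_2$ over $K'$. In particular, this restriction is irreducible.

Let $L\subset K'$ be the decomposition field of a place above $v$. Then $K'/L$ is solvable, and $L$ has a place $v'$ with $L_{v'}=K_v$. By solvable descent \cite[Lemma 1.3]{BLGHT11}, $\rho|_{\Gal_L}$ is attached to a cuspidal representation $\Pi$ over $L$. By (b) it has parallel weight two. By (d) and local-global compatibility \cite[Theorem 2.1.1]{BLGGT14}, the component $\Pi_{v'}$ is supercuspidal. Hence $\Pi$ transfers to a quaternion algebra over $L$ which is split at exactly one real place and at all finite places different from $v'$. By Carayol \cite{Car86}, $\rho|_{\Gal_L}$ is then a constituent of $V_\ell J_0\otimes\Qlbar$, where $J_0/L$ is the Jacobian of a Shimura curve.

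Put $J=\Res_{L/K}J_0$. Then $\rho$ is a constituent of $V_\ell J\otimes\Qlbar$. By Faltings \cite{Fal83}, this representation is semisimple with commutant $\End^0_K(J)\otimes\Qlbar$. So $\rho$ is the image of an idempotent of this algebra. Let $E\subset\Qlbar$ be a number field over which $\End^0_K(J)$ becomes a product of matrix algebras. Our idempotent is conjugate to an idempotent $\varepsilon\in\End^0_K(J)\otimes E$, and we put $C=\varepsilon(J\otimes E)$. The free $E_\ell$-module $V_\ell C$ satisfies $V_\ell C\otimes_{E_\ell}\Qlbar\iso\rho$. It therefore has rank two, and $\dim C=[E:\Q]$.
\end{proof}

\section{Abelian surfaces with quaternionic multiplication}\label{sec:qm}
\subsection{The Shimura curve of discriminant six}
Let $B/\Q$ be the quaternion algebra ramified exactly at $2$ and $3$, and let $\Ord\subset B$ be a maximal order. The two-sided fractional ideals of $\Ord$ modulo $\Q^\times$ form a group $W\iso(\Z/2\Z)^2$.

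\begin{defi}
A \textbf{QM-surface} over a $\Q$-scheme is an abelian scheme $A$ of relative dimension two with a ring homomorphism $\Ord\to\End(A)$. Over an algebraically closed field, an \textbf{Atkin--Lehner isogeny} is an $\Ord$-linear quasi-isogeny $\mu\colon A'\to A$ such that $\mu(TA')=\fa\,TA$ for a two-sided fractional ideal $\fa$ of $\Ord$.
\end{defi}
The module $TA$ is free of rank one over $\Ord\otimes\widehat\Z$, so $\fa$ is determined by $\mu$. The pairs $(A,\eta)$ of a QM-surface and an $\Ord$-linear isomorphism $\eta\colon\Ord/5\Ord\to A[5]$ have a fine moduli scheme $X(5)$. It is smooth and projective of dimension one over $\Q$, see \cite[\S2]{Buz97}.

\begin{prop}\label{prop:shimura}
There is a finite morphism $j\colon X(5)\to\P^1_\Q$, whose value $j(A)$ at $(A,\eta)$ is independent of $\eta$, with the following properties.
\begin{enumerate}
\item Over an algebraically closed field, $j(A')=j(A)$ if and only if there is an Atkin--Lehner isogeny $A'\to A$.
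\item The morphism $j$ has ramification index $6$ at every point above $0$.
\item If $j(A)$ is transcendental over $\Q$, then $\End^0_B(A)=\Q$.
\end{enumerate}
\end{prop}
\begin{proof}
This is classical, see \cite[\S3.1]{Elk98} and \cite[Chapter 43]{Voi21}. The group $W$ acts on the coarse moduli curve $X$ of QM-surfaces by $A\mapsto A/A[\fa]$, and $j$ is the projection to $X/W$. This gives (1). Over $\CC$, the curve $X/W$ is the quotient of the upper half plane by the triangle group of signature $(2,4,6)$, and the components of $X(5)$ are quotients by torsion-free subgroups. So $X/W$ has genus zero, and $j$ has three branch points, of indices $2$, $4$ and $6$. Each is determined by its index and is therefore rational. We choose an isomorphism $X/W\iso\P^1_\Q$ sending the last one to $0$. Finally, a QM-surface with $\End^0_B(A)\neq\Q$ is isogenous to the square of an elliptic curve with complex multiplication, and is thus defined over $\overline\Q$.
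\end{proof}

\begin{lem}\label{lem:potgood}
A QM-surface over a finite extension of $\Q_p$ has potentially good reduction.
\end{lem}
\begin{proof}
We may assume that the reduction is semistable. The rational character group of the toric part is a module over the division algebra $B$, and its $\Q$-dimension is at most $2$. Hence it is zero.
\end{proof}

\subsection{Attaching Galois representations to field elements}\label{sub:construction}
For the rest of this section, let $F$ be a Galois-trivial extension of a number field $K$, and let $t\in F\setminus K$. Then $t$ is transcendental over $\Q$.

Choose a point $y=(A,\eta)\in X(5)(\bar F)$ with $j(A)=t$. It is defined over a finite Galois extension $F_1/F$. Since $j({}^gA)=t$ for all $g\in\Gal_K=\Gal_F$, we can choose Atkin--Lehner isogenies
\[\mu_g\colon{}^gA\longrightarrow A,\]
with ideals $\fa_g$, which depend only on the image of $g$ in $\Gal(F_1/F)$. By Proposition \ref{prop:shimura} (3),
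\[c(g,g'):=\mu_g\circ{}^g\mu_{g'}\circ\mu_{gg'}^{-1}\]
is a locally constant $2$-cocycle with values in $\Q^\times$. The element $g$ induces an isomorphism $VA\to V({}^gA)$, and we put $r(g):=\mu_g\circ g\in\Aut_B(VA)$. Then
\begin{equation}\label{eq:projective}
r(g)r(g')=c(g,g')\,r(gg')\qquad\text{and}\qquad r(g)\,TA=\fa_g\,TA.
\end{equation}
In particular, $g\mapsto[\fa_g]$ is a continuous homomorphism $\Gal_K\to W$.

We now follow Ribet. By a theorem of Tate, $\mathrm H^2(\Gal_K,\overline\Q^\times)=0$ for the trivial action, see \cite[\S6]{Ser77} and \cite[Theorem 6.3]{Rib04}. Hence there are a number field $E$ and a locally constant function $\beta\colon\Gal_K\to E^\times$ with
\[c(g,g')=\beta(g)\beta(g')\beta(gg')^{-1}.\]
We enlarge $E$ so that $B\otimes E\iso\mathrm M_2(E)$, and choose an idempotent $e\in B\otimes E$ of rank one. By \eqref{eq:projective}, the rule $g\mapsto\beta(g)^{-1}r(g)$ is a $B\otimes E$-linear action of $\Gal_K$ on $VA\otimes E$. It is continuous on each $V_\ell A\otimes E$.

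\begin{defi}
Put $\cV_\ell:=e(V_\ell A\otimes E)=\prod_{\lambda\mid\ell}\cV_\lambda$. The \textbf{representations attached to $t$} are the actions
\[\rho_{t,\lambda}\colon\Gal_K\longrightarrow\GL(\cV_\lambda)\iso\GL_2(E_\lambda)\]
given by $\beta^{-1}r$.
\end{defi}
We keep all choices fixed, except that we may enlarge $E$. This has the effect of extending scalars.

\begin{prop}\label{prop:specialization}
Let $v$ be a finite or real place of $K$, and let $y_v=(A_v,\eta_v)\in X(5)(\bar K_v)$ be the specialization of $y$ under $\pi_v$. Then $j(A_v)=\pi_v(t)$, and specialization is an $\Ord$-linear isomorphism $TA\iso TA_v$. Moreover, $e(A_v\otimes E)$ has a model $\cA_v/K_v$ of $\GL_2(E)$-type such that the induced isomorphisms
\[\cV_\ell\lisim V_\ell\cA_v\]
are $\Gal_{K_v}$-equivariant for all $\ell$.
\end{prop}
\begin{proof}
Choose a finite Galois extension $F'/F$ containing $F_1$, such that all $\mu_g$ are defined over $F'$ and $\beta$ factors through $\Gal(F'/F)$. Let $k'\subset\bar K_v$ be the fixed field of $\Gal_{K_v}\cap\Gal_{F'}$, and let $R\subset F'$ be the valuation ring of $\pi_v$. The group $\Gal(k'/K_v)$ acts on $R$, and $\pi_v\colon R\to k'$ is an equivariant homomorphism of $\Q$-algebras.

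Since $X(5)$ is proper, $y$ extends to an $R$-point. So $A$ extends to a QM-surface $\widetilde A$ over $R$, whose base change along $\pi_v$ is a model of $A_v$ over $k'$. This gives $j(A_v)=\pi_v(t)$. Over the valuation ring of $\pi_v$ in $\bar F$, the finite \'etale group schemes $\widetilde A[n]$ are constant, which gives $TA\iso TA_v$.

Homomorphisms between the generic fibers of abelian schemes over a normal noetherian domain extend uniquely \cite[Proposition I.2.7]{FC90}. This remains true over $R$, which is a filtered union of normal finitely generated $\Q$-algebras. For $g\in\Gal_{K_v}$, the quasi-isogeny $\mu_g$ thus extends to $R$ and specializes to
\[\mu_{g,v}\colon{}^gA_v\longrightarrow A_v.\]
These maps have the same cocycle $c$, and $\mu_{g,v}\circ g$ corresponds to $r(g)$ under $VA_v\iso VA$. Hence the maps $\beta(g)^{-1}\mu_{g,v}$ form an $E$-linear descent datum on $e(A_v\otimes E)$ relative to $k'/K_v$. Galois descent is effective for abelian varieties up to isogeny \cite[Theorem 8.2]{Rib04}. We obtain $\cA_v/K_v$, of dimension $[E:\Q]$, on whose Tate module $g$ acts by $\beta(g)^{-1}r(g)$.
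\end{proof}

\begin{prop}\label{prop:system}
There is a finite set $S$ of finite places of $K$ such that the following holds.
\begin{enumerate}
\item For every finite $u\notin S$ and every $\lambda$ of different residue characteristic, $\rho_{t,\lambda}$ is unramified at $u$. The trace of Frobenius lies in $E$ and is independent of $\lambda$.
\item For every finite $u\notin S$ and every $\lambda$ of the same residue characteristic, $\rho_{t,\lambda}$ is crystalline at $u$ with Hodge--Tate weights $\{0,1\}$ for every embedding $K_u\to\overline{E}_\lambda$.
\item Every complex conjugation has determinant $-1$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a $\Gal_K$-stable $\Z_5$-lattice $\Lambda\subset\cV_5$. Let $S$ consist of the places above $5$ and the finitely many places at which the finite module $\Lambda/5\Lambda$ is ramified. Let $u\notin S$. By Lemma \ref{lem:potgood}, $\cA_u$ has potentially good reduction. So inertia at $u$ acts on $\Lambda$ through a finite subgroup of $1+5\End(\Lambda)$. This group is torsion-free, and hence $\cA_u$ has good reduction by the criterion of N\'eron, Ogg and Shafarevich.

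Now (1) and (3) follow from Proposition \ref{prop:specialization} and Lemma \ref{lem:compatible}. In (2), the representation is crystalline because $\cA_u$ has good reduction. The module
\[\Lie(\cA_u)\otimes_{K_u}\bar K_u=e(\Lie(A_u)\otimes E)\]
is free of rank one over $\bar K_u\otimes E$, since $\Lie(A_u)\otimes E$ is free of rank two and carries an action of $\mathrm M_2(E)$. By the Hodge--Tate decomposition, each of the weights $0$ and $1$ therefore occurs once at every embedding.
\end{proof}

\subsection{Monodromy at the elliptic point}
By Proposition \ref{prop:shimura} (2), the ideal sheaf of the fiber $j^{-1}(0)$ is the sixth power of an invertible ideal sheaf. We fix an integer $N\geq1$ and an extension of $j$ to a morphism $\mathcal X\to\P^1$ of proper $\Z[1/N]$-schemes for which this remains true. These choices do not depend on $F$ or $t$.

\begin{defi}
A finite place $v$ of $K$ is \textbf{admissible} if it does not divide $30N$ and the order of its residue field is congruent to $2$ modulo $3$.
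\end{defi}
If $\zeta_3\notin K$, then admissible places exist by Chebotarev's theorem.

\begin{prop}\label{prop:irreducible}
Let $v\mid p$ be admissible and assume that $\pi_v(t)$ is a uniformizer of $K_v$. Let $k_m/K_v$ be the unramified extension of odd degree $m$. For $\lambda\nmid p$, the representation $\rho_{t,\lambda}$ is absolutely irreducible on $\Gal_{k_m}$. For $\lambda\nmid3p$, the same holds for its reduction modulo $\lambda$.
\end{prop}
\begin{proof}
Let $I\subset\Gal_{K_v}$ be the inertia group. A pro-$3$ Sylow subgroup $I_3\subset I$ is isomorphic to $\Z_3$. Let $\tau$ be a topological generator of $I_3$.

Step 1: We claim that $\tau$ does not fix $y_v$.

Let $k'=K_v(y_v)$. By properness, $y_v$ extends to a point of $\mathcal X$ over the ring of integers of $k'$. Pulling back the ideal sheaf of the fiber above $0$, we find that $j(y_v)=\pi_v(t)$ generates the sixth power of an ideal. Hence $6$ divides the ramification index $[I:I\cap\Gal_{k'}]$, and $I_3\not\subset\Gal_{k'}$.

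Step 2: We claim that, for all $\lambda\nmid p$, the ratio of the eigenvalues of $\rho_{t,\lambda}(\tau)$ is a nontrivial root of unity of $3$-power order.

By Lemma \ref{lem:compatible} (2), applied to $\cA_v$, the element $\rho_{t,\lambda}(\tau)$ has finite order, necessarily a power of $3$. Its characteristic polynomial is determined by the traces of $\tau$ and $\tau^2$, so it is independent of $\lambda$. It suffices to show that $\rho_{t,\lambda}(\tau)$ is not a scalar for one $\lambda\mid5$.

Suppose that it is. Since $V_5A\otimes_{\Q_5}E_\lambda\iso\cV_\lambda^2$, the element $r(\tau)$ acts on $V_5A$ by a scalar. As $W$ is a $2$-group, $[\fa_\tau]$ is trivial. Hence a rational multiple $\mu$ of $\mu_\tau$ is an isomorphism ${}^\tau A\to A$, and $\mu\circ\tau$ acts on $T_5A$ by some $a\in\Z_5^\times$. Therefore
\[\tau(y)=({}^\tau A,\tau\circ\eta)=(A,a\eta)\quad\text{in }X(5)(\bar F).\]
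The action of $\F_5^\times$ on level structures is defined over $\Q$, so $\tau^4(y)=y$. As $\tau^4$ also generates $I_3$, it follows that $\tau$ fixes $y$. By the equivariance of $\pi_v$ it fixes $y_v$, contrary to Step 1.

Step 3: We prove irreducibility.

Let $q$ be the order of the residue field of $v$. By the conjugacy of Sylow subgroups, there is a lift $\phi\in\Gal_{K_v}$ of Frobenius which normalizes $I_3$. Then $\phi^m$ and $\tau$ lie in $\Gal_{k_m}$, and
\[\phi^m\tau\phi^{-m}=\tau^{q^m}.\]
Suppose that one of the representations in the statement becomes triangular over an algebraic closure of its coefficient field. Let $\psi$ be the ratio of the two diagonal characters. Then $\psi(\tau)^{q^m-1}=1$. By Step 2, $\psi(\tau)$ is a nontrivial root of unity of $3$-power order, and this persists modulo $\lambda$ if $\lambda\nmid3$. This is impossible, because $q^m-1\equiv1\bmod3$.
\end{proof}

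\section{The Galois characterization}\label{sec:proof}
Throughout this section, $K$ is a totally real number field. We fix an admissible place $v$ of $K$, with residue characteristic $p$.

\subsection{Rationality of local values}
Let $F/K$ be Galois-trivial and let $t\in F\setminus K$ be such that $\pi_v(t)$ is a uniformizer of $K_v$. We use the notation of Section \ref{sub:construction}.

\begin{prop}\label{prop:globalvariety}
After enlarging $E$, there is an abelian variety $C/K$ of $\GL_2(E)$-type such that $V_\lambda C\iso\cV_\lambda$ as $E_\lambda[\Gal_K]$-modules for every prime $\lambda$ of $E$.
\end{prop}
\begin{proof}
There are infinitely many primes $\ell\equiv3\bmod4$ modulo which $p$ is a nonzero square. Choose such a prime $\ell\geq7$ that is unramified in $K$ and does not lie below the set $S$ of Proposition \ref{prop:system}. Then $K_v(\zeta_\ell)/K_v$ is unramified, and its degree divides the odd number $(\ell-1)/2$.

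Fix an embedding $E\subset\Qlbar$, with corresponding prime $\lambda_0$. The representation $\rho_{t,\lambda_0}\otimes\Qlbar$ satisfies conditions (a) and (b) of Proposition \ref{prop:modularity} by Proposition \ref{prop:system}, and conditions (c) and (d) by Proposition \ref{prop:irreducible}. We obtain an abelian variety $C/K$. Passing to the compositum of the two coefficient fields in $\Qlbar$, we may assume that $C$ is of $\GL_2(E)$-type.

At almost all places of $K$, the traces of Frobenius on $V_\lambda C$ and on $\cV_\lambda$ are elements of $E$ that do not depend on $\lambda$. They agree for $\lambda=\lambda_0$. By the theorems of Chebotarev and of Brauer and Nesbitt, $V_\lambda C$ and $\cV_\lambda$ have the same semisimplification for every $\lambda$. By Faltings \cite{Fal83}, $V_\lambda C$ is semisimple with commutant $\End^0_{K,E}(C)\otimes_EE_\lambda$. This algebra has dimension one for $\lambda=\lambda_0$, and hence for all $\lambda$. So every $V_\lambda C$ is absolutely irreducible, and therefore isomorphic to $\cV_\lambda$.
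\end{proof}

\begin{prop}\label{prop:rational}
We have $\pi_v(t)\in K$.
\end{prop}
\begin{proof}
Let $C/K$ be as in Proposition \ref{prop:globalvariety}.

Step 1: We claim that there is an $E$-linear quasi-isogeny $h\colon\cA_v\to C_{K_v}$ such that
\[\theta_\ell\colon\cV_\ell\iso V_\ell\cA_v\xrightarrow{V_\ell h}V_\ell C\]
is $\Gal_K$-equivariant for every prime $\ell$.

The abelian varieties $\cA_v$ and $C_{K_v}$ have isomorphic $\lambda$-adic representations for all $\lambda$. The first has potentially good reduction, and hence so does the second. By Proposition \ref{prop:irreducible}, Theorem \ref{thm:isogeny} applies and provides $h$. By the last assertion of that theorem, a $\Gal_K$-equivariant $E_\ell$-linear isomorphism $\cV_\ell\to V_\ell C$ differs from $\theta_\ell$ by an element of $E_\ell^\times$. Thus $\theta_\ell$ is $\Gal_K$-equivariant as well.

Step 2: We claim that $\pi_v(t)$ is algebraic.

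Let $P=(B\otimes E)e$, a two-dimensional $E$-vector space. For any object $Y$ with an action of $B\otimes E\iso\mathrm M_2(E)$, the natural map $P\otimes_EeY\to Y$ is an isomorphism. Hence $h$ induces an $E$-linear quasi-isogeny
\[\Theta\colon A_v\otimes E\longrightarrow(P\otimes_EC)_{\bar K_v}.\]
In particular, $A_v$ is an isogeny factor of $C^2_{\bar K_v}$. Homomorphisms and finite subgroups of abelian varieties do not change under an extension of algebraically closed fields of characteristic zero. So $A_v$ is the base change of a QM-surface $A_0$ over $\bar K$, and $\Theta$ is defined over $\bar K$. We get $\pi_v(t)=j(A_0)\in\bar K$.

Step 3: We claim that $j(A_0)$ is fixed by $\Gal_K$.

We identify $TA_0=TA_v=TA$. By Step 1, the map $VA\otimes E\to P\otimes_EVC$ induced by $\Theta$ intertwines $\beta^{-1}r$ with the Galois action on $VC$. Let $g\in\Gal_K$. Since $C$ is defined over $K$, we can form the $E$-linear quasi-isogeny
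\[\nu_g:=\beta(g)\cdot\Theta^{-1}\circ{}^g\Theta\colon{}^gA_0\otimes E\longrightarrow A_0\otimes E.\]
For $x\in VA_0\otimes E$ we have
\[\nu_g(gx)=\beta(g)\,\Theta^{-1}\bigl(g\,\Theta(x)\bigr)=r(g)x.\]
Regard $\nu_g$ as an element of $\Hom^0({}^gA_0,A_0)\otimes E$, and apply a $\Q$-linear map $E\to\Q$ with $1\mapsto1$. As $r(g)$ preserves $VA_0$, we obtain an element $\mu'_g\in\Hom^0({}^gA_0,A_0)$ with
\[\mu'_g\circ g=r(g)\quad\text{on }VA_0.\]
It follows that $\mu'_g$ is an $\Ord$-linear quasi-isogeny. By \eqref{eq:projective}, it maps $T({}^gA_0)$ onto $\fa_g\,TA_0$, so it is an Atkin--Lehner isogeny. Proposition \ref{prop:shimura} (1) now gives $g(j(A_0))=j({}^gA_0)=j(A_0)$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{thm}\label{thm:main}
Let $K$ be a totally real number field, $F$ a field and $\sigma\colon\Gal_K\to\Gal_F$ an isomorphism. Then $F$ carries a unique henselian valuation with residue field isomorphic to $K$. Its value group is divisible, and the residue field of $\bar F$ can be identified with $\bar K$ in such a way that $\Gal_F$ acts on it through $\sigma^{-1}$.
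\end{thm}
\begin{proof}
By Theorem \ref{thm:constants}, we may assume that $F/K$ is Galois-trivial and that $\sigma^{-1}$ is the restriction map. By Lemma \ref{lem:henselian} (2), it suffices to show that the place $\pi_v|_F$ has residue field $K$.

Let $x\in F$ with $\pi_v(x)\neq\infty$. We may assume that $x\notin K$. Since $K$ is dense in $K_v$, there is an element $a\in K$ such that $\pi_v(x)-a$ is a uniformizer. Proposition \ref{prop:rational} applies to $t=x-a$ and shows that $\pi_v(x)=\pi_v(t)+a$ lies in $K$.
\end{proof}

The converse is Lemma \ref{lem:henselian} (1). So the conjecture of the introduction holds for $K$.

\begin{cor}\label{cor:hilbertian}
Let $K$ be a totally real number field and $F$ a field with $\Gal_F\iso\Gal_K$. If $F$ is Hilbertian or a subfield of $\R$, then $F\iso K$.
\end{cor}
\begin{proof}
We have to show that the valuation of Theorem \ref{thm:main} is trivial. Suppose that its maximal ideal $\mathfrak m$ contains an element $x\neq0$. By Hensel's lemma, every element of $1+\mathfrak m$ is a square. In particular, $1-nx^2$ is a square for all $n\in\Z$, which is impossible in a subfield of $\R$. Moreover, for every $b\in F^\times$, one of $1+xb$ and $1+x/b$ is a square. The irreducible polynomials $Y^2-(1+xT)$ and $Y^2-T(T+x)$ therefore have no common irreducible specialization in $F$, so $F$ is not Hilbertian.
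\end{proof}

\begin{rem}
The assumption that $K$ is totally real is used twice. It ensures that admissible places exist, and it is needed in Proposition \ref{prop:modularity}. If the conclusion of Proposition \ref{prop:modularity} holds over a number field $K$ with $\zeta_3\notin K$, as the conjecture of Fontaine and Mazur on abelian varieties predicts, then the proof of Theorem \ref{thm:main} applies to $K$ without change.
\end{rem}

\end{document}
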